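# The Steinitz constant of $\ell_\infty^d$ has order $\sqrt d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every finite zero-sum family in $[-1,1]^d$ can be ordered so that all partial sums have sup-norm $O(\sqrt d)$. This proves the $\ell_\infty$ Steinitz conjecture and improves the bound $d$ of Grinberg and Sevastyanov. The same bound follows for $\ell_p^d$ with $2\le p\le\infty$, and for every norm whose unit ball is a zonoid.

## 1. Introduction

The Steinitz constant $S(X)$ of a normed space $X$ is the least $S$ such that every finite zero-sum family in the unit ball has an ordering whose partial sums have norm at most $S$. Grinberg and Sevastyanov [GS] proved $S(X)\le\dim X$. It has long been conjectured that $S(\ell_2^d)$ and $S(\ell_\infty^d)$ are $O(\sqrt d)$; see [Bá, BN].

For $n$ vectors in $\ell_\infty^d$, Banaszczyk [B12] obtained $O(\sqrt{d\log n})$, and Bansal and Garg [BG] made this algorithmic. The work of Altschuler and Tikhomirov [AT] gives $O(\sqrt d)$ when $d\ge(\log n)^{1+o(1)}$. OpenAI announced a proof of the Euclidean conjecture in October 2026 (see [RW]), but this gives only $O(d)$ in $\ell_\infty^d$. The proof of the Komlós conjecture [GFL] does not control partial sums. To my knowledge, even $S(\ell_\infty^d)=o(d)$ was open.

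**Theorem 1.** $S(\ell_\infty^d)\le C\sqrt d$ for an absolute constant $C$.

**Corollary 2.** If the unit ball of a $d$-dimensional space $X$ is a zonoid, then $S(X)=O(\sqrt d)$. In particular, $S(\ell_p^d)=\Theta(\sqrt d)$ uniformly for $2\le p\le\infty$.

We do not use the announced Euclidean theorem. We make no claim about running time or about signing a sequence in a prescribed order.

**Method.** Our proof has parallels with the scheme of Bansal, Dadush and Garg [BDG]. They hold a set at zero discrepancy by linear algebra while it has many live variables. Afterwards they charge its discrepancy to an energy, using approximate orthogonality. They prove feasibility by duality and a count of singular values.

Here, a *direction* is held at a prescribed value while many unscheduled vectors span it (Sections 4 and 5). The remaining error is governed by a game. The dual of this game is a martingale, and approximate orthogonality and a singular-value count charge the error to its energy (Section 3). The few scales at which many directions disappear together are handled by a variant of Banaszczyk's method (Section 2).

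**Standard tools.** Write $|\cdot|$ for the Euclidean norm. Besides [GS], Prékopa's theorem and the Shapley–Folkman lemma, we use the following.

* **Linear algebra.** The fractional coordinates of $x\in[0,1]^m$ can be changed, preserving $r$ given linear functionals, until at most $r$ remain fractional.
* **Transference.** Let $Q$ be closed, symmetric and convex. Suppose every ordered subfamily of a finite family has signs with all prefix sums in $Q$. If the family sums to zero, it has an ordering with partial sums in $Q$ [Ch]. Also, any coefficients in $[0,1]$ can be rounded to $\{0,1\}$ with error in $Q$ [LSV].
* **Grünbaum.** A convex set of log-concave probability at least $3/4$ contains the barycenter.
* **Weyl and Rotfel'd.** For $0<p<1$, let $\|A\|_{S_p}^p$ be the sum of the $p$-th powers of the singular values. It is subadditive, and it is at least $\sum_i|\lambda_i(A)|^p$.
* **Burkholder and Doob.** Let $S$ be the maximal function or the square function (including the initial value) of a real martingale with final value $X$. The weak $L^1$ inequalities give $\mathbb E S^p\le C_p(\mathbb E|X|)^p$ for $0<p<1$.

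We may assume that $d$ is a large power of two.

## 2. Prefix balancing along a short flag

We use Banaszczyk's transform and backward induction [B98, B12], with a compactly supported density in the spirit of [AT, GFL]. For convex $K$, put
$$K*v=\{x:x\pm v\in K\}+[-2v,2v].$$
This set is convex, and each $x\in K*v$ has $x+v\in K$ or $x-v\in K$. Measuring length in units of $v$, the transform deletes the chords of $K$ shorter than $2$ and extends the others by $1$ at both ends.

**Lemma 3.** There is an absolute $\delta_0>0$ with the following property. Let $\mu$ be a log-concave probability measure with density $e^{-V}$, and let $K$ be compact and convex with $\mu(K)\ge3/4$. Suppose that for every $x\in K$, the function $s\mapsto V(x+sv)$ has second derivative at most $\delta_0$ on $[-64,64]$. Then $\mu(K*v)\ge\mu(K)$.

*Proof.* Extend a chord of length $\ell\le64$ by $r\le64$ at both ends. On the extended chord the density is within a factor $1.01$ of an exponential, which is convex. So the two extensions have at least $1.9r/\ell$ times the mass of the chord.

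Let $A(s)$ be the mass of the chords of length at least $s$. It is log-concave by Prékopa's theorem. Taking $r=\ell$ shows that the chords shorter than $64$ have mass at most $\mu(K^c)$. Hence $A(64)\ge1/2$.

Put $\lambda=\log(A(0)/A(2))$. The deleted mass is at most $\lambda$. For $s=2,4,8,16,32$, log-concavity gives $A(s)-A(2s)\ge s\lambda/4$. The extensions therefore add at least $5\cdot1.9\lambda/8\ge\lambda$. ∎

**Lemma 4.** There is $R=O(\sqrt d)$ with the following property. Let $H_1\supseteq\dots\supseteq H_{L+1}=\{0\}$ be subspaces, and let $L\log(48m)\le d^{0.7}$. Then there are closed symmetric convex sets with
$$K_{L+1}\subseteq[-R,R]^d,\qquad K_i=Z_i+H_i,\qquad 0\in Z_i=Z_i+H_{i+1}\subseteq K_{i+1},$$
for which the following holds. Given $c\in Z_i$ and at most $m$ pairs $(v_t,w_t)\in H_i\times\mathbb R^d$ of sup-norm at most $1$, there are signs such that, for every $r$,
$$c\pm\sum_{t\le r}\epsilon_tv_t\in K_{i+1},\qquad \Big\|\sum_{t\le r}\epsilon_tw_t\Big\|_\infty\le R.$$

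*Proof.* Put $\phi(x)=(1-x^2)^{-6}$ and $\psi=\phi^{4/3}$, so that $\phi''\le180\psi$. Let $\mu$ have density proportional to $\exp(-\sum_j\phi(y_j/R))$ on $(-R,R)^d$. In this cube define
$$K_{L+1}=\Big\{y:\sum_j\psi(y_j/R)\le C_1d\Big\}.$$
For one coordinate, $\Pr(\psi>d)=O(e^{-d^{3/4}})$. With $\lambda=d^{-1/4}/2$,
$$\mathbb E[e^{\lambda\psi};\psi\le d]\le1+\lambda\,\mathbb E[\psi e^{\phi/2}]=1+O(\lambda).$$
Hence $\mu(K_{L+1}^c)\le e^{-d^{3/4}/3}$ for a suitable constant $C_1$.

On $K_{L+1}$ we have $1-(y_j/R)^2\ge(C_1d)^{-1/8}$. A move of sup-norm at most $64$ therefore at most doubles each $\psi(y_j/R)$. Within that distance of $K_{L+1}$, the potential has second derivative at most $360C_1d/R^2$ along any vector in $[-1,1]^d$. Choose $R=O(\sqrt d)$ to make this at most $\delta_0/3$.

Given $K_{i+1}$, put $B=K_{i+1}\times K_{i+1}\times K_{L+1}$. For an admissible sequence of length $n$, define
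$$B_n=B,\qquad B_{t-1}=B\cap\big(B_t*(v_t,-v_t,w_t)\big).$$
Let $Z_i$ consist of the $c$ with $(c,c,0)\in B_0$ for every admissible sequence, and put $K_i=Z_i+H_i$. These sets are closed, since $Z_i$ is compact modulo $H_{i+1}$. All the other claims follow from the definitions once $Z_i$ is nonempty.

Call a coset of $H_i$ good if $K_{i+1}\cap K_{L+1}$ has conditional measure at least $1-1/(24m)$ on it. Take the product of two copies of this conditional measure and one copy of $\mu$, and run the recursion with $B\cap K_{L+1}^3$ in place of $B$. By Lemma 3, every resulting set has measure at least $1-(m+1)/(8m)\ge3/4$. By Grünbaum's inequality, $Z_i$ contains the conditional barycenter. So $K_i$ contains every good coset, and Markov's inequality gives
$$\mu(K_i^c)\le24m\big(\mu(K_{i+1}^c)+\mu(K_{L+1}^c)\big).$$
By induction, $\mu(K_i^c)\le(48m)^Le^{-d^{3/4}/3}<1$. ∎

## 3. An energy inequality and two games

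In this section $p=10/11$.

**Lemma 5.** Let $\Delta_t\in\mathbb R^d$ and $v_t\in[-4,4]^d$ for $t\le m$, where $m\le D$. Put
$$\sigma_j^2=\sum_t\Delta_t(j)^2,\qquad \tau_t^2=\sum_{s<t}\langle\Delta_s,v_t\rangle^2,$$
and let $\alpha=D^{-1/10}\|\sigma\|_p$ and $\beta=1+D^{-3/5}\|\tau\|_p$. Then
$$\sum_t|\langle\Delta_t,v_t\rangle|\lesssim D^{2/5}m^{1/10}\big(\alpha\beta^{3/10}+\beta^{3/4}\big).$$

Here $\sigma_j^2$ is the energy of coordinate $j$, and $\tau_t$ measures the failure of orthogonality.

*Proof.* Let $\lambda_h$ be the $h$-th largest summand. Among the indices of the $h$ largest, at least $\lceil h/2\rceil$ have $\tau_t\le\bar\tau:=(2/h)^{1/p}\|\tau\|_p$.

Put $\kappa=(h/(D\beta))^{1/2}$ and choose $r=\lceil\kappa h/2\rceil$ of these indices at random. Let $\Gamma=(\langle\Delta_s,v_t\rangle)$ be the resulting $r\times r$ matrix, and let $U$ be its part with $s<t$. By averaging, some choice has $\|U\|_F^2\le2\kappa r\bar\tau^2$.

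The matrix $\Gamma-U$ is triangular, with diagonal entries at least $\lambda_h$ in modulus. Also, $\Gamma$ is a sum over $j$ of rank-one matrices of norm at most $4\sqrt r\,\sigma_j$. Therefore
$$r\lambda_h^p\le\|\Gamma-U\|_{S_p}^p\le(4\sqrt r\,\|\sigma\|_p)^p+r(\sqrt{2\kappa}\,\bar\tau)^p.$$
It follows that
$$\lambda_h\lesssim r^{-3/5}\|\sigma\|_p+\sqrt\kappa\,\bar\tau\lesssim D^{2/5}h^{-9/10}(\alpha\beta^{3/10}+\beta^{3/4}).$$
Sum over $h\le m$. ∎

Suppose $D\ge d$ and the $\Delta_t$ are the differences of a martingale in the unit ball of $\ell_1^d$, where the first may be its initial value. Then
$$\mathbb E\alpha^{2p}=O(1).\tag{1}$$
To see this, put $A_t=\sum_j(\sum_{s\le t}\Delta_s(j)^2)^{p/2}$ and let $\xi$ be the final value. Burkholder's and Hölder's inequalities give
$$\mathbb E[A_\infty-A_{t-1}\mid\mathcal F_t]\lesssim\sum_j\big(|\Delta_t(j)|+\mathbb E[|\xi_j|\mid\mathcal F_t]\big)^p\lesssim d^{1-p}.$$
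Since $A_\infty^2\le2\sum_t(A_t-A_{t-1})(A_\infty-A_{t-1})$, we get $\mathbb EA_\infty^2\lesssim d^{2(1-p)}$, which implies (1).

### The games

A game is a finite tree whose play changes a position $y\in\mathbb R^d$. It has three kinds of nodes.

* At a *choice node*, the adversary picks a child.
* At a *sign node* labelled $v$, the adversary adds $v$ or $-v$.
* At a *control node*, the player adds an element of a given symmetric set $\mathcal C$, a sum of a subspace and finitely many segments.

The player finally pays $\|y\|_\infty$. At every node the value $V(y)$ is convex, even, polyhedral and $1$-Lipschitz in the sup-norm.

The *rounding game* on a list $A$ repeats the following until $A$ is empty. First the adversary may call for a *test*: the player adds any element of $\operatorname{span}A$, and a sign node labelled by the first element of $A$ follows. Then the adversary deletes any one element of $A$.

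**Lemma 6.** Suppose the value at $y$ is less than $R_1$ at the start of a rounding game. Then every $x\in[0,1]^A$ has a rounding $x'\in\{0,1\}^A$ such that the value after the rounding game, at $y+\sum_{v\in A}(x'_v-x_v)v$, is less than $R_1$.

*Proof.* Let $K$ be the convex set of positions with value less than $R_1$ just before the first deletion. It contains $y$, and for some $c$ it contains both $y+\sum c_vv\pm v_1$. One of $x+c\pm e_1$ lies outside $(0,1)^A$. Move $x$ towards it until some coordinate is integral. The position stays in $K$. Delete that element and use induction. ∎

Games A and B below have rounds $i=1,\dots,L$ and subspaces $H_1\supseteq H_1'\supseteq H_2\supseteq\dots\supseteq H_{L+1}=\{0\}$. Each round has a finite interval of integer *steps*. All the adversary's options come from fixed finite sets.

In round $i$ the adversary *announces* a list of vectors $u\in H_i\cap[-2,2]^d$, each with an integer *level* $j(u)$. The lists have prescribed maximum lengths, summing to at most $70d$. For the current list, let $m_j$ be the number of vectors of level $j$, and put
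$$\mathcal S_l=\Big\{\sum_{j(u)>l}c_uu:\ |c_u|\le2(j(u)-l)\Big\}.$$

**Game A.** A round opens with the control $H_i$. The adversary then skips the round, or announces a list and picks a starting step. Each step $l$ from then on is as follows.

1. For each *age* $a\ge0$ in turn, the adversary picks a batch of at most $120\cdot2^{-a}m_{l-a}$ vectors, and the rounding game is played on it. Each vector is $u$ or $u-u'$ with $j(u)=j(u')=l-a$. Each $u$ occurs at most $60$ times in the batch.
2. The control $\mathcal S_l$ follows.

**Game B.** A round opens with the announcement. The adversary may skip any step. A step $l$ that is not skipped is as follows.

1. For each age $a$ with $120\cdot2^{-a}m_{l-a}\ge1$, the adversary may pick one vector in $(u+H_i')\cap[-2,2]^d$, where $j(u)=l-a$.
2. The control $\mathcal S_l+H_i'$ follows, and then a sign node for each vector picked.

**Proposition 7.** Both games have initial value $V(0)<R_1$, where $R_1=O(\sqrt d)$.

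*Proof.* **Duality.** Start from a subgradient $M$ of the value at $0$. At a choice or sign node, $M$ is a convex combination of subgradients of the maximizing branches. Move to these branches with the corresponding probabilities.

At a control node, play an optimal $c$. Then $M$ remains a subgradient. Moreover, $V(y+c-c')\le V(y)$ for all $c'\in\mathcal C$, so $\langle M,c\rangle=-\sup_{c'\in\mathcal C}\langle M,c'\rangle$. In particular, $M$ is orthogonal to the subspace part of $\mathcal C$.

This defines a random play and a martingale $M$ in the unit ball of $\ell_1^d$, with
$$V(0)=\mathbb E\sum_{\text{sign nodes}}\epsilon\langle M_{\rm after},v\rangle-\mathbb E\Pi.\tag{2}$$
Here $\Pi$ is the sum, over the visited controls involving $\mathcal S_l$, of
$$\sum_{j(u)>l}2(j(u)-l)|\langle M,u\rangle|.$$
Put $D=8400d$ and $x=\mathbb E\Pi/\sqrt D$.

**Classes.** Classify the sign nodes by their age $a$ and by their step modulo $2a+1$. A play has at most $D2^{-a}$ nodes in a class. Fix a class, and let $v_1,v_2,\dots$ be its labels, padded with zeros.

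Let $N_t$ be the value of $M$ at the control preceding the $t$-th node of the class, or the final value if there is no such node. These are values at stopping times. So the class contributes at most $\mathbb E\sum_t|\langle N_{t+1},v_t\rangle|$ to (2).

Let $s<t$. If node $s$ is in an earlier round, then $\langle N_s,v_t\rangle=0$. In Game A this holds because every play passes through each opening control. In Game B it follows from the control $H_i'$. If node $s$ is in an earlier step $l$ of the same round, then every $u$ involved in $v_t$ satisfies
$$j(u)-l\ge a+1.\tag{3}$$

We now choose differences $\Delta_t$ for which
$$\mathbb E\sum_t\tau_t^p\lesssim D^{1-p}(\mathbb E\Pi)^p.\tag{4}$$

**Game A.** Take $\Delta_t=N_{t+1}-N_t$. If $s\le t$ belong to the same batch, then $\langle N_s,v_t\rangle=0$. In particular, $\langle N_{t+1},v_t\rangle=\langle\Delta_t,v_t\rangle$. This vanishes if the same batch element is tested again, and in that case we replace $v_t$ by $0$. The replacement is legitimate because Lemma 5 is pathwise. Each announced $u$ now occurs in at most $60$ labels of the class.

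Consider the martingale $\langle M,u\rangle$ from the announcement until the control of step $j(u)-1$, sampled at the times of the class. Take it to be zero if the round starts after that step. Let $X_u$ be its final value, and let $S_u$ be the sum of its square and maximal functions.

For $s\le t$, the sequence $\langle N_s,v_t\rangle$ consists of zeros, then consecutive values of one such martingale or a difference of two, then zeros. Hence $\tau_t\lesssim S_u+S_{u'}$. Number the vectors $u$ in order of announcement. Then $\mathbb ES_u^p\lesssim(\mathbb E|X_u|)^p$ and $\sum_u|X_u|\le\Pi$, so Hölder's inequality gives (4).

**Game B.** Treat even and odd $t$ separately, with $\Delta_t=N_{t+1}-N_{t-1}$ and $N_0=0$. Each $u$ occurs at most once in the class. Also, $\langle N_s,v_t\rangle=\langle N_s,u\rangle$ within a round. By (3),
$$\sum_t\tau_t\le2\sum_t\sum_{s<t}|\langle N_s,v_t\rangle|\le2\Pi,$$
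which gives (4).

The terms $|\langle N_{t-1},v_t\rangle|$ remain. A given control at step $l$ and a given $u$ produce at most one such term per age. By (3), at most $j(u)-l$ ages are possible. Over all classes, these terms therefore sum to at most $\Pi/2$.

**Conclusion.** By (4), $\mathbb E\beta^p\lesssim(1+x)^p$. By (1),
$$\mathbb E\alpha\beta^{3/10}\le(\mathbb E\alpha^{3/2})^{2/3}(\mathbb E\beta^{9/10})^{1/3}\lesssim(1+x)^{3/10}.$$
Lemma 5 and (2) now give
$$V(0)\le C\sqrt D\,(1+x)^{3/4}\sum_{a\ge0}(2a+1)2^{-a/10}-\tfrac12x\sqrt D=O(\sqrt d).\qquad∎$$

## 4. Scales and bundles

We now start the proof of Theorem 1. Put
$$W=d^3,\qquad\Lambda=d^{C_*},\qquad\varepsilon=\Lambda^{-1/4}.$$
We write *poly* for a quantity at most $d^c$, where $c$ is absolute and independent of $C_*$. *Tiny* means of size at most $\varepsilon\cdot\mathrm{poly}$. The integer $C_*$ is fixed so large that all tiny quantities below are at most $1$. Then $d$ is taken large in terms of $C_*$.

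A *schedule* gives each vector $v_i$ a probability measure $\mu_i$ on the circle $\mathbb R/\mathbb Z$. A *path* of the schedule is a function on the circle whose increment over each arc $J$ is $\sum_i(\mu_i(J)-|J|)v_i$. It suffices to find a schedule of point masses with a path of sup-norm $O(\sqrt d)$, and with $O(\sqrt d)$ vectors at any one time. Subfamilies can be scheduled separately, since paths add.

The *grid* $N$ divides the circle into $N$ equal cells. A function is *linear on a grid* if it is continuous, and affine on each cell.

Set aside the vectors with $|v|\le\varepsilon$. For the others let $G=\sum vv^T$, and let $F_k$ be the span of the eigenvectors of $G$ with eigenvalue at least $\Lambda^k$. The *scale* of $v$ is the largest $j$ with $\operatorname{dist}(v,F_j)\le\varepsilon$. At most $d$ scales occur. At most $d\Lambda^k/\varepsilon^2$ vectors have scale less than $k$.

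**Bundles.** Group the vectors by scale $j$. If $\dim F_j-\dim F_{j+5}\le\sqrt d$, subdivide the group so that the projections of each part to $F_j\cap F_{j+5}^\perp$ have diameter at most $\varepsilon$. This gives $\exp(O(\sqrt d\log d))$ *types*. Cut each type into sets of $2W$ vectors, setting aside the remainder. Split each set into two *bundles* of size $W$.

For a random split, the bundle sums $s,s'$ satisfy $\mathbb E(ss^T+s's'^T)\succeq\frac12\sum vv^T$, where the sum is over the set. Indeed, if $\bar v$ is its mean, then
$$\mathbb E(s-s')(s-s')^T\succeq\sum(v-\bar v)(v-\bar v)^T,\qquad s+s'=2W\bar v.$$
By Shapley–Folkman, we can fix the splits so that the total of $ss^T$ over all bundles is within poly of its expectation. For a set $B$ of bundles, write $G(B)=\sum_Bss^T$ and $s(B)=\sum_Bs$.

**Pools.** Let $k_0=\lceil d^{0.6}\rceil$, and let $P_{k_0-1}$ contain all bundles. For $k\ge k_0$ put $T=\Lambda^k$ and obtain $P_k$ from $P_{k-1}$ as follows. Remove the bundles of scale less than $k$. Then, if $F_k\ne F_{k+1}$, repeatedly remove a bundle with
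$$|T(G(P)+TI)^{-1}s|>\varepsilon,$$
where $P$ is the current pool.

By the Sherman–Morrison formula, each such removal lowers $\operatorname{tr}\,G(P)(G(P)+TI)^{-1}\in[0,d]$ by at least $\varepsilon^2/T$. So at most $3d\Lambda^{k+1/2}$ bundles lie outside $P_k$. With $G_k=G(P_k)$, it follows that
$$G\preceq2G_k+\mathrm{poly}\cdot\Lambda^{k+1/2}I.\tag{5}$$

Define $\|w\|_k^2=T\,w^T(G_k+\varepsilon^2TI)^{-1}w$. We claim that
$$\|w\|_k\le\mathrm{poly}\cdot|w|\quad(w\in F_{k+1}),\qquad \|s\|_k\le\mathrm{poly}\quad(s\in P_k).\tag{6}$$
The first bound follows from (5) and $\Lambda^{k+1}ww^T\preceq|w|^2G$. If $F_k=F_{k+1}$, the second follows from the first, because $s$ is within $W\varepsilon$ of $F_k$. Otherwise write $s=G_ka+Ta$ with $a=(G_k+TI)^{-1}s$. Then $\|G_ka\|_k^2\le Ta^TG_ka\le|s|^2$, and $\|Ta\|_k\le1$ by the removal rule.

Set aside all vectors outside $P_{k_0}$. Apart from those with $|v|\le\varepsilon$, at most $\exp(O(d^{0.6}\log d))$ vectors have been set aside. Center these, order them by Lemma 4 with $L=1$ and transference, and give them equally spaced times. Their path is $O(\sqrt d)$. Treat the vectors with $|v|\le\varepsilon$ in the same way, using [GS]. It remains to schedule $P_{k_0}$.

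Call $k\ge k_0$ a *stage* if $F_k\ne F_{k+2}$. There are at most $2d$ stages. The sets $X_k=P_k\setminus P_{k+1}$ partition $P_{k_0}$, and $X_k$ is empty unless $k$ is a stage.

## 5. Allocation with a prescribed path

A *request of order* $j>k_0$ is an $F_j$-valued function that is bounded by poly and linear on the grid $\Lambda^{j-2}$. It may depend on the outcomes of the stages up to $j-2$. We allow poly requests in all.

**Proposition 8.** The stages can be run in increasing order with the following outcome.

1. Stage $k$ assigns each bundle of $X_k$ to a cell of the grid $N_k=\Lambda^{k-1}$. The exceptions are poly bundles at each grid point, which are divided fractionally between the two adjacent cells.
2. Each cell meets at most $\Lambda^3$ vectors of $X_k$.
3. Spread the assigned masses uniformly over their cells. The resulting *fluid schedule* of $P_{k_0}$ has a path within a tiny distance of the sum of all requests.

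*Proof.* We serve a request of order $j$ at the first stage $k\ge j-1$. There $F_{k+1}=F_j$. If there is no such stage, then $F_j=\{0\}$.

The remaining pool is always assigned to the cells of a current grid $N$, initially $N=1$. The current path $Y$ equals the sum of the served requests, a *pending error*, and tiny terms. The pending error is linear on the current grid. Its values are combinations of bundle sums from the remaining pool, with total absolute coefficient at most poly.

Put $z(B)=\sum_B(1,s)$. For every cell $C$ and every remaining stage $j$, we maintain
$$G(P_j\cap C)\succeq(1-\theta)\frac{G_j}N-AI,\qquad\Big|z(X_j\cap C)-\frac{z(X_j)}N\Big|\le\theta\frac{|X_j|}N+A.\tag{7}$$
As long as $\theta\le1/2$ and $A\le\Lambda^{1/2}/2$, a stage will increase $\theta$ by $\mathrm{poly}/\Lambda$ and $A$ by poly, with exponents independent of the stage. So $\theta\le\mathrm{poly}/\Lambda$ and $A\le\mathrm{poly}$ throughout.

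The *lift* of a bundle lists its sum $s$ and its contributions to all the quantities in (7). It has poly coordinates. Stage $k$ has three parts.

**Subdivide.** In each old cell, apply [GS] to the centered lifts, in the norm given by their symmetric convex hull. Cut the ordering into nearly equal packets, one for each half-cell of the grid $N_k$. Each initial union of packets has its proportional share of the lifts, up to a combination with total coefficient poly. Thus (7) holds for the packets with $N=2N_k$. Add the change of path to the pending error $E$.

We also need to compare packet sums. The increment of $Y$ over an old cell is at most poly, and each earlier $X_j$ satisfies (7) on its own grid. Subtracting their contributions shows that every packet $H$ satisfies
$$\Big|s(H)-\frac{s(P_k)}{2N_k}\Big|\le\mathrm{poly}+\frac{\theta}{N_k}\sum_{j<k}|X_j|\le\mathrm{poly}\cdot\Lambda^{1/2}.\tag{8}$$

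**Exchange.** At a point $t$ of the grid $N_k$, let $H^-$ and $H^+$ be the packets on its left and right. Let $w$ be the sum at $t$ of the requests now being served, minus $E(t)$. By (6), $\|w\|_k\le\mathrm{poly}$. By (7),
$$M:=G(H^+)+\Lambda^{1/2}I\succeq\frac{G_k+\varepsilon^2\Lambda^kI}{4N_k}.$$
For $s\in H^+$ put $c_s=s^TM^{-1}w$. Then $|c_s|\le4\|s\|_k\|w\|_k/\Lambda\le\delta$ for a fixed $\delta=\mathrm{poly}/\Lambda$. Also,
$$\Big|w-\sum c_ss\Big|=\Lambda^{1/2}|M^{-1}w|\le2\varepsilon\|w\|_k.$$
Move a fraction $\delta+c_s$ of each bundle in $H^+$ to the left cell. Move a fraction $\delta$ of each bundle in $H^-$ to the right cell. By (8), this changes $Y(t)$ by $w$ plus a tiny vector. All the fractions are at most $2\delta$, so (7) persists with the stated increases.

**Round.** At each grid point, use linear algebra to preserve the transferred lifts while leaving only poly bundles fractional. Round those belonging to $P_{k+1}$ arbitrarily. This creates the next pending error, which is zero after the last stage.

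Finally, item 2 follows from (7) and $|X_k|\le3d\Lambda^{k+3/2}$. ∎

Immediately after stage $k$, we convert the fluid schedule of $X_k$ to point masses. We record the changes of path, together with suitable requests, in $O(1)$ functions called *accounts*. Each account starts at zero and will end with sup-norm $O(\sqrt d)$.

Put $b_k=\dim F_k-\dim F_{k+10}$, so that $\sum_kb_k\le10d$. A stage is *wide* if $b_k>\sqrt d$, and *narrow* otherwise.

## 6. Wide stages

We use one account for each residue modulo $5$. Let $k_1<\dots<k_L$ be the wide stages with that residue, so $L\le10\sqrt d$. Apply Lemma 4 with $H_i=F_{k_i}$ and $m=\Lambda^3$.

After stage $k_i$, the account $y$ will be bounded by poly, be $(\mathrm{poly}\cdot\Lambda^{k_i+2})$-Lipschitz, and lie within a tiny distance of $8K_{i+1}$. This distance grows only additively from stage to stage.

Let $k=k_i$. At each point of the grid $\Lambda^{k-2}$, take the point $y'\in8K_i$ nearest to $y$. Choose $c\in Z_i\cap H_{i+1}^\perp$ with $8c-y'\in H_i$. Since $Z_i\subseteq[-R,R]^d+H_{i+1}$, we have $|c|\le R\sqrt d$.

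Request the linear interpolation of $8c-y'$, with order $k$, and add it to the account. The account is now within a tiny distance of $8c(t)$, where $c(t)\in Z_i$ is the interpolation of $c$. For $i=1$, take $c=0$ and make no request. Put
$$Q_t=\{x:c(t)\pm x\in K_{i+1}\}.$$

Let $P$ be the projection onto $F_k$. At each point $t$ of the grid $N_k$, assign each member of a divided bundle to one of the two cells. By Lemma 4 and transference, the projected error can be kept in $2Q_t$. Only poly vectors are involved, so the error is at most poly and its component outside $F_k$ is tiny.

In a cell with left endpoint $t$, apply Lemma 4 and transference to the centered versions of the pairs
$$\big(Pv,\ Pv+(v-Pv)/\varepsilon\big).$$
These have sup-norm at most $6$. We obtain an ordering whose projected centered partial sums lie in $6Q_t$. The second component shows that the centered partial sums are at most poly, with tiny components outside $F_k$.

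Divide the cell into equal slots, and spread the vectors over the slots in this order. Add both changes of path to the account. The function $c$ varies by at most $\mathrm{poly}/\Lambda$ on the cell. Convexity therefore puts the account within a tiny distance of $2K_{i+1}+6K_{i+1}=8K_{i+1}$. The other two invariants follow from the construction.

Finally, place each vector at the end of its slot. This changes the path by at most $1$ per wide stage, and hence by $O(\sqrt d)$ in total.

## 7. Narrow stages

Fix a narrow stage $k$. Put $b=b_k\ge1$, and let $\pi$ be the projection onto $F_k\cap F_{k+5}^\perp$. It has rank at most $b$.

Represent each bundle of $X_k$ by the projection $u$ of one of its members onto $F_k$. Every member is within $4\varepsilon$ of $u+F_{k+5}$. For scales at least $k+5$ this is immediate. For smaller scales it follows from the definition of types, because $b_k\le\sqrt d$.

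Describe the schedule of a bundle by its *count*, which rises from $0$ to $W$ and multiplies the mean of the bundle. Call a function *harmless* if it is bounded by poly, linear on the grid $\Lambda^{k+3}$, and within a tiny distance of $F_{k+5}$.

Suppose we change poly counts at each time, by amounts $e_u$. The path then changes by $\sum e_uu$ plus a harmless term. The whole change is harmless if $\sum e_u\pi u=0$. At the end of the stage, one request of order $k+5$ cancels all harmless terms up to a tiny error.

### 7.1 Reduction to few streams

A *stream* is an integer number of members of one bundle, spread uniformly over one cell. We decompose $X_k$ into $O(1)$ *generations*. Generation $g$ has at most $7b$ streams in each cell of the grid $N_kd^g$.

**Generation 0.** At each grid point, use linear algebra to reduce the number of divided bundles to $b$, preserving the sum of the counts times $\pi u$. This is harmless. Round the remaining counts up or down, as specified in Section 7.2. The parts of these bundles become streams.

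**The next generation.** In each current cell, consider the whole bundles that are not yet streams. Choose among them a set $S$ whose vectors $\pi u$ form a basis of maximum volume for the span of all their $\pi u$. Every other $\pi u$ has coefficients at most $1$ in modulus in this basis.

Halve the cell $\log_2d$ times, distributing the bundles outside $S$ as follows. At each halving, start with the fraction $1/2$ of every item on the left. Preserve the sum of the fractions over whole bundles, and also over partial bundles. First preserve the full vector sum as well, leaving at most $d+2$ fractional items. Then preserve only the corresponding sum of the $\pi u$, leaving at most $b+2$.

Each halving is harmless. It at least halves the number of whole bundles per cell. It turns $r$ partial bundles into at most $r/2+b+2$ per cell. So each final cell has at most $2b+4$ partial bundles.

At each new grid point, at most $(b+2)\log_2d$ counts outside $S$ are nonintegral. Round them down. Cancel the effect under $\pi$ by changing each count in $S$ by at most $(b+2)\log_2d$. This is harmless. Then round the counts in $S$ up or down, as specified in Section 7.2. They remain increasing, since their original increments were $W/d=d^2$.

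The partial bundles and the parts of $S$ are the streams of the new generation. Each generation divides the number of whole bundles per cell by at least $d$. After $3C_*+1$ generations none remain.

### 7.2 The accounts

For each generation and each residue of $k$ modulo $5$, we keep a *boundary*, a *stream* and a *jump* account. The first two follow Game A, and the third follows Game B. The rounds are the narrow stages with that residue, with $H_i=F_k$, $H_i'=F_{k+5}$, and lists of length at most $7b_k$.

Call a position *safe* at a node if its value there is less than $R_1$. Safe sets are convex. We keep every value of each account safe, starting from Proposition 7.

To open a round of Game A, apply an optimal control at each point of the grid $\Lambda^{k-2}$ and interpolate. The account is already linear on this grid, so it stays safe.

The value after this control is invariant under $H_{i+1}$, so we may take the new positions orthogonal to $H_{i+1}$. The adversary may skip all remaining rounds, so these positions have norm at most $R_1\sqrt d$. The control is therefore a valid request of order $k$. In the first round no request is needed, because the value is even and convex.

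The up-or-down roundings of Section 7.1 involve at most $b$ counts at each grid point. Announce their representatives, and play them as one batch of age $0$. Lemma 6 gives a rounding that keeps the boundary account safe. Interpolation keeps it safe between grid points.

### 7.3 Scheduling the streams

Consider a cell $I$ of length $2^{-l_0}$, whose streams have representatives $u$ and sizes $w_u$. Let $j(u)$ be the least $j\ge l_0$ with $w_u2^{l_0-j}\le40$. Announce this list in the stream and jump games. For $l=l_0+1,l_0+2,\dots$, perform the following operations at the points of the grid $2^l$ interior to $I$.

1. Round the counts of the streams with $j(u)=l$. Their integer increments become *tokens*, each spread uniformly over its cell. Streams with $j(u)=l_0$ consist of tokens from the start.
2. In each cell of the grid $2^{l-1}$, pair up the tokens of each level $j<l$. Send the two tokens of a pair to opposite halves. This changes the path at the midpoint by $\pm(u-u')/2$.
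3. *Retire* each unpaired token. Assign it an unused member of its bundle, and place that vector at the midpoint.
4. Change the count of each stream with $j(u)>l$ by at most $2(j(u)-l)$ for each of the two accounts, interpolating linearly.

If $j(u)>l_0$, the original increments of $u$ on the grid $2^{j(u)}$ lie in $(20,40]$. Operations 4 and 1 change them by at most $\sum_{g\ge1}8g2^{-g}+2=18$. So every stream has between $0$ and $60$ tokens per cell.

The number of tokens of each level per cell at least halves at each later step. Hence the bounds on batches and ages in both games hold. All tokens retire on grids no finer than $\Lambda^{k+3}$.

**The stream account** receives the changes from operations 1 and 2, and its share of operation 4. At each interior grid point, operations 1 and 2 are roundings of the batches of Game A. Choose them by Lemma 6, and then apply an optimal control from $\mathcal S_l$. The endpoints of $I$ are safe at every step, because the adversary may start at any step. By convexity, the account stays safe on $I$.

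**The jump account** receives the changes from operation 3, and its share of operation 4. Placing $v$ at a midpoint adds a sawtooth. It vanishes at the ends of the cell and has one-sided values $\pm v/2$ at the midpoint. Up to a tiny error, we may replace $v$ by a vector of $(u+F_{k+5})\cap[-2,2]^d$.

Play the retiring vectors in step $l$ of Game B. Add the optimal control as a tent function on the cell. Both one-sided values at the midpoint are then safe, by convexity. The values at the ends of the cell remain safe, because the adversary may skip the step. So the account stays safe throughout the cell.

The $\mathcal S_l$ part of this control is supplied by operation 4. Its $F_{k+5}$ part is at most poly, since all safe positions in Game B lie in $[-R_1,R_1]^d$. Summed over the cells and steps, these parts form a request of order $k+5$.

Replacing the bundle means by the assigned members is harmless. Indeed, it affects only bundles that have been started and not finished, and there are at most poly of these at any time.

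## 8. Completion of the proofs

*Proof of Theorem 1.* By Proposition 8, the fluid schedule has a path equal to the sum of the requests, up to a tiny error. Every request was either added to an account or used to cancel harmless terms.

The final schedule of $P_{k_0}$ therefore has a path consisting of the accounts, the $O(\sqrt d)$ term at the end of Section 6, and tiny terms. There are $O(1)$ accounts. Each wide account ends with sup-norm at most $8R+1$, and each narrow account with sup-norm less than $R_1$.

At any one time, each wide stage places at most one vector. A dyadic midpoint is used by $O(1)$ narrow stages, each of which places $O(\log d)$ vectors there.

Add the families set aside in Section 4. Cut the circle and order the vectors by time, breaking ties arbitrarily. Since the total sum is zero, every partial sum is a difference of two values of the path, plus $O(\sqrt d)$ vectors. ∎

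*Proof of Corollary 2.* By [RR], for every zonoid $B\subset\mathbb R^d$ there is a linear map $T$ with $B\subseteq T[-1,1]^m\subseteq2B$ and $m=O(d)$. Lift a zero-sum family in $B$ to the cube and subtract the mean of the lifts, which $T$ annihilates. Order the result by Theorem 1 and apply $T$.

For $p\ge2$, the unit ball of $\ell_p^d$ is a zonoid, because its dual space embeds isometrically in $L_1$.

The lower bound is classical. Take a normalized $d\times d$ Hadamard matrix and delete its constant column. The rows sum to zero and have $\ell_p$-norm at most $d^{1/p}$. Any $d/2$ of them have a sum of Euclidean norm $d/2$, and hence of $\ell_p$-norm at least $d^{1/p}\sqrt d/2$. ∎
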